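# Optimal lower bounds for resonances of real potentials in even dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $V\neq0$ be a real, bounded, compactly supported potential on $\mathbb R^d$, with $d$ even. The best known lower bounds on the number of resonances of $-\Delta+V$ for general $V$ grow more slowly than $\log r$. We prove that Vodev's upper bound $Car^d$, for resonances of modulus at most $r$ and argument at most $a$, is sharp for every such $V$ when $Cr^{d-1}\le a\le e^{cr}$. For all coupling constants outside a set of capacity zero, every nonphysical sheet carries at least $cr^d$ resonances. With no exception, every nonphysical sheet carries infinitely many resonances, with a polynomial lower bound.

## 1. Introduction

Let $d\ge2$ be even and $V\in L^\infty_c(\mathbb R^d;\mathbb R)$. The cut-off resolvent of $-\Delta+V$ at energy $\lambda^2$ continues meromorphically from $0<\arg\lambda<\pi$ to the logarithmic cover of $\mathbb C\setminus\{0\}$. Its poles are the *resonances*, and we count them with multiplicity. Let $n_m(r)=n_m(r;V)$ be the number of resonances with $|\lambda|\le r$ on the sheet
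$$\Lambda_m=\{m\pi<\arg\lambda<(m+1)\pi\}.$$
Let $\mathcal N(r,a)$ be the number with $|\lambda|\le r$ and $|\arg\lambda|\le a$. Vodev [V1, V2] proved in 1994 that
$$\mathcal N(r,a)\le Ca\big(r^d+(\log a)^d\big),\qquad r,a>1. \tag{1.1}$$
It has remained open whether a matching lower bound, or any polynomial lower bound, holds for every real $V\ne0$. Reality is essential, because there are nonzero complex potentials with no nonzero resonances [C2].

### Previous results

*General real potentials.* Let $\mathcal N_*(r)$ count the resonances with $1/r<|\lambda|<r$ and $|\arg\lambda|<\log r$.

- For smooth $V\neq0$, Sá Barreto [SB] ($d\ge4$) and Chen [Ch] ($d=2$) proved that
$$\limsup_{r\to\infty}\frac{\mathcal N_*(r)}{(\log r)(\log\log r)^{-s}}=\infty\qquad(s>1).$$
- For bounded $V\ne0$, Christiansen [C5] proved that $\limsup \mathcal N_*(r)/(\log r)^{1-\varepsilon}=\infty$, with an extra hypothesis at zero energy when $d=4$.

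These results do not give a resonance on any prescribed sheet.

*Special potentials.*

- The relation $\limsup\log n_m(r)/\log r=d$ for $m\neq0$ holds for Baire generic potentials (Christiansen–Hislop [CH]). It also holds for potentials of fixed sign that are bounded away from zero on a ball (Christiansen [C3]).
- Cunningham [Cu] recently obtained asymptotics of order $r^d$ for positive multiples of the indicator of a ball. He extended them, outside a pluripolar set, to analytic families that are supported in that ball and contain such a potential. He also showed that Baire generic potentials attain the maximal density along a sequence of radii.

For obstacles, Christiansen [C4] proved $n_{\pm1}(r)\ge cr^d$. That proof uses a volume term in the wave trace which vanishes for potentials.

### New results

In all three theorems, $d\ge2$ is even and $V\in L^\infty_c(\mathbb R^d;\mathbb R)$ is nonzero. There is no other assumption.

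**Theorem A.** *There are $c,C>0$ such that, for every sufficiently large $r$,*
$$n_m(r)\ge cr^d$$
*for all integers $|m|\le e^{cr}$, with at most $Cr^{d-1}$ exceptions. Moreover, (1.1) is sharp:*
$$c\,a\,r^d\le \mathcal N(r,a)\le C\,a\,r^d\qquad\text{for } Cr^{d-1}\le a\le e^{cr}.$$

**Theorem B.** *There are $c>0$ and a set $\mathcal E\subset\mathbb R$ of logarithmic capacity zero, hence of Hausdorff dimension zero, such that*
$$\liminf_{r\to\infty}\frac{n_m(r;zV)}{r^d}\ge c\qquad\text{for all } z\in\mathbb R\setminus\mathcal E\text{ and all } m\neq0.$$

**Theorem C.** *Let $p=\max(1,d-3)$. For every $m\ne0$,*
$$\limsup_{r\to\infty}\frac{n_m(r)}{r^p}>0\qquad\text{and}\qquad \liminf_{r\to\infty}\frac{n_m(r)}{(r/\log r)^p}>0 .$$
*In particular, every nonphysical sheet contains infinitely many resonances.*

We do not prove that one can take $\mathcal E=\{0\}$. Thus the bound $cr^d$ for a prescribed sheet and a prescribed coupling remains open. Odd dimensions are not treated.

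### Method

The starting point is the mechanism behind the trace formula of Galkovskii and Nazarov [GN], which extends one of Savchuk and Shkalikov [SS]. They expand a resolvent trace to second order inside a contour integral. The quadratic term concentrates on the diagonal and survives as a sum of squares, namely of the atoms of the potential.

We apply this to the scattering matrix $I+K(x)$. Its quadratic term concentrates on the diagonal of $\mathbb S^{d-1}\times\mathbb S^{d-1}$ and is a sum of squares of size $|x|^{d-3}$ (Lemma 2.2). Because $d-3$ is odd, this term survives in a contour integral, which gives Theorem C.

The same term shows that $K(x)$ has at least $c|x|^{d-1}$ eigenvalues of size $1/|x|$. In Section 4 we deduce that one Taylor coefficient of $w\mapsto\det(I+wK)$ reaches size $e^{cr^d}$. Theorems A and B follow from this.

The reduction to a determinant is from [CH], and Lemma 2.1 is a standard type of estimate going back to [Z]. The use of half-plane function theory follows [CH, C3]. Subharmonicity in a parameter of the potential was introduced into this subject in [C1]. For basic potential theory see [R].

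**Notation.** Constants $c,C>0$ depend only on $V$ and $d$ unless stated otherwise. We write $\mathbb S=\mathbb S^{d-1}$, $\sigma=1/(d-1)$, and
$$H(s,t)=\{\lambda:\operatorname{Im}\lambda\ge0,\ s\le|\lambda|\le t\},$$
where $0\le\arg\lambda\le\pi$. The trace and Hilbert–Schmidt norms are $\|\cdot\|_1$ and $\|\cdot\|_2$, and $s_j$ denotes singular values. Inner products are linear in the first argument.

## 2. The determinant

Fix a ball $B\supset\operatorname{supp}V$, and let $R_0(\lambda)$ be the free resolvent compressed to $L^2(B)$. Define $E(\lambda):L^2(\mathbb S)\to L^2(B)$ and $\beta(\lambda)$ by
$$E(\lambda)h(y)=\int_{\mathbb S}e^{i\lambda y\cdot\omega}h(\omega)\,d\omega,\qquad \beta(\lambda)=\pi(2\pi)^{-d}\lambda^{d-2}.$$
We use two standard facts, from [A] and [CH] respectively:
$$\|R_0(\lambda)\|\le C/|\lambda|\qquad(0\le\arg\lambda\le\pi,\ |\lambda|\ge1), \tag{2.1}$$
$$R_0(e^{im\pi}\lambda)=R_0(\lambda)-im\beta(\lambda)E(\lambda)E(\bar\lambda)^*\qquad(m\in\mathbb Z). \tag{2.2}$$

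Call $(\lambda,z)\in\mathbb C^2$ *admissible* if $\operatorname{Im}\lambda\ge0$, $|\lambda|\ge1$ and $\|zVR_0(\lambda)\|\le\frac12$. For $z$ in a bounded set, this holds for all large $|\lambda|$ by (2.1). Near admissible pairs define the holomorphic functions
$$K(\lambda,z)=-i\beta(\lambda)E(\bar\lambda)^*\big(I+zVR_0(\lambda)\big)^{-1}VE(\lambda),$$
$$F(\lambda,w,z)=\det\big(I+wK(\lambda,z)\big)=\sum_{k\ge0}e_k(\lambda,z)w^k .$$
We omit $z$ when $z=1$, and we write $K_0(\lambda)=K(\lambda,0)$.

We also use the following standard fact ([CH, §2]; see also [C3, §3] and [Cu, §2]).

> **(R)** Let $z$ be real and $(\lambda,z)$ admissible, with $\operatorname{Im}\lambda>0$. The multiplicity of $e^{im\pi}\lambda$ as a resonance of $-\Delta+zV$ equals the order of $\lambda$ as a zero of $F(\cdot,mz,z)$.

It comes from factoring the invertible operator $I+zVR_0(\lambda)$ out of $I+zVR_0(e^{im\pi}\lambda)$, using (2.2) and cyclicity of the determinant.

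Let $\Pi_L$ be the orthogonal projection of $L^2(\mathbb S)$ onto polynomials of degree less than $L$, with $\Pi_0=0$. Its rank is at most $CL^{d-1}$.

**Lemma 2.1.** *Uniformly over admissible pairs, for $L\ge0$ and $j,k\ge1$,*
$$\|K(I-\Pi_L)\|_1\le e^{C|\lambda|-L},\qquad s_j(K)\le e^{C|\lambda|-cj^\sigma},\qquad |e_k|\le e^{k(C|\lambda|-ck^\sigma)}. \tag{2.3}$$
*For each $\rho\ge1$ there is an integer $N_\rho\le C\rho^{d-1}$ such that, if $|\lambda|\le\rho$ and $|w|\le e^\rho$,*
$$\sum_{j>N_\rho}|w|s_j(K)\le\tfrac12,\qquad \sum_{k>N_\rho}|e_kw^k|\le1,\qquad |F|\le e^{C\rho^d}. \tag{2.4}$$

*Proof.* Expand $e^{i\lambda y\cdot\omega}$ in its Taylor series. Terms of degree less than $L$ do not contribute to $E(\lambda)(I-\Pi_L)$, so
$$\|E(\lambda)(I-\Pi_L)\|_2\le C\sum_{l\ge L}\frac{(C|\lambda|)^l}{l!}\le e^{C'|\lambda|-L}.$$
Likewise $\|E(\bar\lambda)\|_2\le e^{C|\lambda|}$. This gives the first bound in (2.3). The second follows by taking $L=\lfloor cj^\sigma\rfloor$, with $c$ so small that $\operatorname{rank}\Pi_L<j$.

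Next,
$$|e_k|=|\operatorname{tr}\wedge^kK|\le\sum_{j_1<\dots<j_k}s_{j_1}\cdots s_{j_k}.$$
In each term $\sum_ij_i^\sigma\ge k^{1+\sigma}/2$. Hence
$$|e_k|\le e^{Ck|\lambda|-ck^{1+\sigma}/4}\Big(\sum_je^{-cj^\sigma/2}\Big)^k,$$
which gives the third bound. Finally, (2.4) follows from (2.3) by taking $N_\rho$ to be a sufficiently large multiple of $\rho^{d-1}$. ∎

**Lemma 2.2 (the quadratic term).** *For admissible $(x,z)$ with $x$ real,*
$$\|K(x,z)\|\le C|x|^{-1},\qquad \|K(x,z)\|_1\le C|x|^{d-2}. \tag{2.5}$$
*There are $r_0\geq 1$ and $c_0>0$ such that, for real $x$ with $|x|\ge r_0$ and $\epsilon=\operatorname{sgn}x$, the following hold.*

1. *$K(x)$ is normal, and its eigenvalues satisfy $|\mu_j|\le\frac12$ and $2\operatorname{Re}\mu_j=-\epsilon|\mu_j|^2$.*
2. *$\|K(x)-K_0(x)\|_1\le C|x|^{d-3}$ and $c|x|^{d-3}\le\sum_j|\mu_j|^2\le C|x|^{d-3}$.*
3. *At least $c_0|x|^{d-1}$ eigenvalues satisfy $|\mu_j|\ge c_0/|x|$.*

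*Proof.* Since $R_0(x)^*=R_0(-x)$, formula (2.2) gives
$$R_0(x)-R_0(x)^*=i\epsilon\beta EE^*,\qquad \beta=\beta(x)>0,\quad E=E(x).$$
Hence $\beta\|E\|^2\le C/|x|$. Also $\beta\|E\|_2^2=C|x|^{d-2}$. These bounds prove (2.5). The difference $K-K_0$ contains one more factor $R_0(x)$, so
$$\|K-K_0\|\le C|x|^{-2},\qquad\|K-K_0\|_1\le C|x|^{d-3},\qquad \|K-K_0\|_2^2\le C|x|^{d-5}. \tag{2.6}$$

(1) For $h\in L^2(\mathbb S)$, put $u=(I+VR_0)^{-1}VEh$ and $v=Eh-R_0u$. Then $u=Vv$. Since $V$ is real,
$$\operatorname{Im}\langle u,Eh\rangle=\operatorname{Im}\langle u,R_0u\rangle=-\tfrac12\epsilon\beta\|E^*u\|^2 .$$
As $Kh=-i\beta E^*u$, this says that $K+K^*=-\epsilon K^*K$. Thus $I+\epsilon K$ is an isometry of index zero, so it is unitary. Together with (2.5), this proves (1).

(2) The upper bound on $\sum|\mu_j|^2=\|K\|_2^2$ follows from (2.5). The kernel of $K_0(x)$ is $-i\beta\widehat V(x(\omega-\theta))$. Parametrize the hemisphere around $\theta$ by
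$$\omega=\eta/x+\sqrt{1-|\eta|^2/x^2}\;\theta,\qquad\eta\in\theta^\perp,\ |\eta|<|x|.$$
Then $d\omega\ge|x|^{1-d}d\eta$, and $x(\omega-\theta)\to\eta$ as $|x|\to\infty$. By Fatou's lemma,
$$\liminf_{|x|\to\infty}|x|^{3-d}\|K_0(x)\|_2^2\ge c\int_{\mathbb S}\int_{\theta^\perp}|\widehat V(\eta)|^2\,d\eta\,d\theta .$$
The right side is positive, since $\widehat V$ is continuous and not identically zero. Now (2.6) gives the lower bound.

(3) Eigenvalues of modulus less than $c_0/|x|$ contribute at most $c_0|x|^{-1}\|K\|_1\le Cc_0|x|^{d-3}$ to $\sum|\mu_j|^2$. Every other eigenvalue contributes at most $Cx^{-2}$. So (3) follows from (2) if $c_0$ is small. ∎

We take $r_0$ so large that $(\lambda,1)$ is admissible whenever $\operatorname{Im}\lambda\ge0$ and $|\lambda|\ge r_0$. By (1), for $m\in\mathbb Z$,
$$|1+m\mu_j|^2=1+m(m-\epsilon)|\mu_j|^2\ge1. \tag{2.7}$$
Also by (1), the nonzero $\mu_j$ are not real. Therefore
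$$\ell_m(x):=\sum_j\operatorname{Log}(1+m\mu_j)=\int_0^m\operatorname{tr}\big[K(x)(I+tK(x))^{-1}\big]\,dt \tag{2.8}$$
is a continuous logarithm of $F(x,m)$ for real $|x|\ge r_0$. Here $\operatorname{Log}$ is the principal branch.

## 3. Function theory in a half-annulus

**Harmonic measure.** In the upper half-disc of radius $R$, the semicircle has harmonic measure
$$\frac2\pi\arg\frac{R+\lambda}{R-\lambda}\le\frac{2|\lambda|}R. \tag{3.1}$$
By squaring, the arc of a quarter-disc has harmonic measure at most $2|\lambda|^2/R^2$.

**Removing zeros.** Let $f$ be holomorphic near $H(s,t)$, with zeros $a_1,\dots,a_n$ there, none of them real. Write
$$f=\mathcal Be^g,\qquad \mathcal B(\lambda)=\prod_{j=1}^n\frac{\lambda-a_j}{\lambda-\bar a_j}, \tag{3.2}$$
with $g$ holomorphic. Then $\log|f|\le\operatorname{Re}g$, with equality on the real axis. On $\mathbb R$, the function $\mathcal B$ has a continuous logarithm bounded by $2\pi n$. Scaling and local integrability of the logarithm bound the area integral:
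$$\int_{H(s,t)}(\operatorname{Re}g)_+\le Ct^2\Big(\max_{H(s,t)}\log^+|f|+n\Big), \tag{3.3}$$
with an absolute constant $C$.

**Carathéodory's transform.** Suppose $\operatorname{Re}g\le A$ with $A>0$, and put $h=g/(2A-g)$. Then
$$|h|\le\min(1,|g|/A),\qquad \operatorname{Re}g\le4A|h|,\qquad |g|\le4A|h|\ \text{ where } |h|\le\tfrac12. \tag{3.4}$$
The last bound follows from $g=2Ah/(1+h)$. The middle bound follows from the last where $|h|\le\frac12$, and from $\operatorname{Re}g\le A$ elsewhere.

**Lemma 3.1.** *Given $D>1$ and $b,C_0>0$, there is $\delta>0$ with the following property. Let $r>0$, and let $f$ be holomorphic near $H=H(r/(4D),4Dr)$. Suppose that*

- *$\log|f|\le C_0r^d$ on $H$;*
- *on each real segment of $H$, $f$ has a continuous logarithm bounded by $\delta r^d$;*
- *$\log|f(i\tau)|\ge br^d/2$ for some $\tau\in[r/D,Dr]$.*

*Then $f$ has at least $\delta r^d$ zeros in $H$.*

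*Proof.* Let $\delta\le1$, and suppose there are fewer zeros. In (3.2), choose $g$ so that $|g|\le8\delta r^d$ on the positive segment.

The function $(\operatorname{Re}g-r^d)_+$ vanishes on both real segments. Extended by zero, it is subharmonic in the full open annulus. By (3.3) and the sub-mean inequality,
$$\operatorname{Re}g\le A:=C_1r^d\quad\text{on } H'=H(r/(2D),2Dr),$$
where $C_1\ge8$ depends only on $D$ and $C_0$.

By (3.4), $|h|\le1$ on $H'$ and $|h|\le\delta$ on its positive segment. That segment has harmonic measure at least some $\vartheta=\vartheta(D)>0$ at $i\tau$. Hence $|h(i\tau)|\le\delta^\vartheta$, and (3.4) gives $b/2\le4C_1\delta^\vartheta$. This is false for small $\delta$. ∎

## 4. A large Taylor coefficient

In this section $r$ is large and $k=\lfloor c_0r^{d-1}\rfloor$, with $c_0$ from Lemma 2.2.

**Lemma 4.1.** *On $[r,4r]$, the function $e_k$ has no zeros and has a continuous logarithm bounded by $Ck\log r$.*

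*Proof.* Fix $x\in[r,4r]$. By Lemma 2.2, all zeros of $F(x,w)=\prod_j(1+w\mu_j)$ lie on the line $\operatorname{Re}w=\frac12$. At least $k$ of them lie in the segment
$$\Sigma=\{w:\operatorname{Re}w=\tfrac12,\ |w|\le4r/c_0\}.$$

Let $P(w)=\sum p_jw^j$ be a finite partial product that includes these $k$ zeros. Let $1\le j\le k$. By Rolle's theorem on the line, $P^{(j-1)}$ has all its zeros $w'$ on the line, and at least one in $\Sigma$. Thus $p_{j-1}\ne0$, and
$$\operatorname{Re}\frac{jp_j}{p_{j-1}}=\operatorname{Re}\frac{P^{(j)}(0)}{P^{(j-1)}(0)}=-\frac12\sum_{w'}\frac1{|w'|^2}\le-\frac c{r^2}.$$
Since $p_0=1$, we get $|p_j|\ge(cr^{-2})^j/j!$. Passing to the full product gives
$$|e_j(x)|\ge\frac{(cr^{-2})^j}{j!},\qquad \operatorname{Re}\frac{e_j(x)}{e_{j-1}(x)}<0\qquad(1\le j\le k).$$

Each ratio $e_j/e_{j-1}$ therefore has a continuous argument in $(\pi/2,3\pi/2)$ on $[r,4r]$. So $e_k$ has a continuous argument bounded by $3\pi k/2$. Finally, $|e_k|\le\|K\|_1^k\le(Cr^{d-2})^k$. ∎

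**Proposition 4.2.** *There are $b>0$ and $D>1$ such that, for every large $r$, some $\tau\in[r/D,Dr]$ satisfies*
$$|e_k(i\tau)|\ge e^{br^d}.$$

*Proof.* Consider the subharmonic function
$$v(\zeta)=\frac1{kr}\log|e_k(r\zeta)| .$$

*Step 1: a lower bound on averages.* By Lemma 4.1, on $[1,4]$ both $v$ and a continuous branch $\phi$ of $(kr)^{-1}\arg e_k(r\zeta)$ are $O(r^{-1}\log r)$.

Let $s\in[2,3]$ and $0<t\le1$. Apply the argument principle to the upper half-disc with centre $s$ and radius $t$. With the Cauchy–Riemann equations, it gives
$$t\,\frac d{dt}\int_0^\pi v(s+te^{i\theta})\,d\theta\ge-\big(\phi(s+t)-\phi(s-t)\big)$$
for all but finitely many $t$. The integral is continuous in $t$. Hence
$$\int_0^\pi v(s+e^{i\theta})\,d\theta\ge\pi v(s)-\int_0^1\frac{\phi(s+t)-\phi(s-t)}t\,dt .$$
We integrate in $s$ and use
$$\Big|\int_2^3\big(\phi(s+t)-\phi(s-t)\big)\,ds\Big|\le4t\max_{[1,4]}|\phi|.$$
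This gives
$$\int_2^3\!\!\int_0^\pi v(s+e^{i\theta})\,d\theta\,ds\ge-C\frac{\log r}r. \tag{4.1}$$

*Step 2: choice of constants.* By (2.3), there are $C_1,\alpha>0$ independent of $r$ such that
$$v(\zeta)\le C_1|\zeta|-2\alpha\qquad(|\zeta|\ge r_0/r).$$
Fix $\varepsilon\in(0,\frac12)$ with $C_1\varepsilon\le\alpha$. Then $v\le-\alpha$ on the arc $|\zeta|=\varepsilon$.

Let $\omega_0$ be the harmonic measure of this arc in $H(\varepsilon,5)$, and put
$$\alpha'=\int_2^3\!\!\int_0^\pi\omega_0(s+e^{i\theta})\,d\theta\,ds>0.$$
Set $C_2=1+50C_1$. Fix $D>\max(5,1/\varepsilon)$ with $\pi C_2/D\le\alpha\alpha'/2$.

*Step 3: the imaginary axis.* Suppose that $v\le1/D$ on $i[\varepsilon,D]$. For large $r$ we also have $v\le1/D$ on $\pm[\varepsilon,D]$, by $|e_k|\le\|K\|_1^k$ and (2.5). On $|\zeta|=D$ we have $v\le C_1D$.

The maximum principle in the two quarter-annuli gives
$$v(\zeta)\le\frac1D+C_1D\cdot\frac{2|\zeta|^2}{D^2}\le\frac{C_2}D\qquad\text{on } H(\varepsilon,5).$$
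A second application, in $H(\varepsilon,5)$, gives $v\le C_2/D-\alpha\omega_0$. So the left side of (4.1) is at most $-\alpha\alpha'/2$. This is impossible for large $r$.

Hence $\log|e_k(i\tau)|>kr/D$ for some $\tau\in[\varepsilon r,Dr]$. Take $b=c_0/(2D)$. ∎

## 5. Proof of Theorem A

Take $b,D,k,\tau$ from Proposition 4.2, and put $N=N_{4Dr}\le Cr^{d-1}$. By (2.4), the polynomial
$$P(w)=\sum_{j\le N}e_j(i\tau)w^j$$
differs from $F(i\tau,w)$ by at most $1$ for $|w|\le e^r$. Also $k\le N$, since $|e_k(i\tau)|>1$.

Let $0<\gamma<1$. Call an integer $m$ with $|m|\le e^{\gamma r}$ *exceptional* if $|F(i\tau,m)|<e^{br^d/2}$. Suppose there are $N+1$ exceptional integers $m_0,\dots,m_N$. Lagrange interpolation gives
$$e^{br^d}\le|e_k(i\tau)|\le\sum_{l=0}^N|P(m_l)|\prod_{j\ne l}\frac{1+|m_j|}{|m_l-m_j|}\le2(N+1)\,e^{br^d/2}\,(2e^{\gamma r})^N .$$
Choose $\gamma$, independently of $r$, so small that $\gamma rN\le br^d/4$. The inequality is then false for large $r$. So at most $N$ integers are exceptional.

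Let $|m|\le e^{\gamma r}$ be nonexceptional. We apply Lemma 3.1 to $f=F(\cdot,m)$. Its first hypothesis holds by (2.4), with $C_0$ independent of $m$ and $\gamma$. This fixes $\delta$. The third hypothesis holds because $m$ is nonexceptional.

For the second, use the logarithm (2.8). Since $K(x)$ is normal, we may order its eigenvalues so that $|\mu_j|=s_j(K)$. The terms with $j>N$ contribute at most $1$, by (2.4). By (2.7), each remaining term has modulus at most $\pi+\log(1+|m|)$. Thus, on the real segments,
$$|\ell_m(x)|\le Cr^{d-1}(1+\gamma r)\le\delta r^d,$$
provided $\gamma$ is small enough and $r$ is large.

Lemma 3.1 and (R) give $n_m(4Dr)\ge\delta r^d$. Replacing $r$ by $r/(4D)$ proves the first assertion.

The sector $|\arg\lambda|\le a$ contains at least $2a/\pi-2$ sheets, all with $|m|\le a$. If $a\le e^{cr}$ and $a$ exceeds a large multiple of $r^{d-1}$, at least $a/2$ of these sheets are nonexceptional. This gives the lower bound on $\mathcal N(r,a)$. The upper bound follows from (1.1), since $\log a\le cr$. ∎

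## 6. Proof of Theorem B

Keep $\tau=\tau(r)$ from Proposition 4.2. Let $Jh(\omega)=h(-\omega)$, $E=E(i\tau)$ and $G=R_0(i\tau)\ge0$. We have $E(-i\tau)=EJ$. The number $\beta=\beta(i\tau)$ is real because $d$ is even. Put
$$W(z)=\beta E^*(I+zVG)^{-1}VE .$$
Then $iK(i\tau,z)=JW(z)$, and we define
$$\Psi(t,z)=F(i\tau,it,z)=\det\big(I+tJW(z)\big).$$

We know that $\Psi$ is large somewhere, and we need it to be large on the line $t=-imz$. That line contains points with $t$ real and $z$ imaginary. At such points the following Harnack inequality applies.

**Lemma 6.1.** *Fix $\rho\ge2$. For large $r$, all real $t\in[-\rho,\rho]$, all $y\in[1,2]$ and all complex $|z|\le\rho$,*
$$|\Psi(t,z)|\le e^{C_\rho r^{d-1}}|\Psi(t,iy)| .$$

*Proof.* For large $r$, the pair $(i\tau,z)$ is admissible for all $|z|\le4\rho$. We have $W(z)^*=W(\bar z)$, so $|\Psi(t,\bar z)|=|\Psi(t,z)|$.

Given $h$, put $u=(I+zVG)^{-1}VEh$ and $v=Eh-zGu$. Then $u=Vv$, and therefore
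$$\operatorname{Im}\langle W(z)h,h\rangle=-\beta\,(\operatorname{Im}z)\,\langle Gu,u\rangle .$$
So $X(z)=J+tW(z)$ has semidefinite imaginary part, of one fixed sign, for $\operatorname{Im}z>0$.

*Reduction to a matrix.* By (2.3), we can choose $1\le L\le C_\rho r$ with
$$\|tW(z)(I-\Pi_L)\|_1\le\tfrac12\qquad(|z|\le4\rho).$$
Let $n=\operatorname{rank}\Pi_L\le C_\rho r^{d-1}$. Write $X$ in blocks with respect to $\Pi_L$ and $I-\Pi_L$, which commute with $J$. Then $JX_{22}=I+Q$ with $\|Q\|_1\le\frac12$.

The $n\times n$ Schur complement $Y=X_{11}-X_{12}X_{22}^{-1}X_{21}$ is holomorphic, and
$$|\Psi|=|\det Y|\,|\det(I+Q)|,\qquad e^{-1}\le|\det(I+Q)|\le e .$$
For $h=(h_1,-X_{22}^{-1}X_{21}h_1)$ we have $\langle Yh_1,h_1\rangle=\langle Xh,h\rangle$. Replacing $Y$ by $-Y$ if necessary, we may therefore assume that $\operatorname{Im}Y\ge0$ for $\operatorname{Im}z>0$.

*The estimate.* For $\eta>0$, the function $\varphi(z)=\operatorname{tr}\operatorname{Log}(Y(z)+i\eta)$ is holomorphic in the upper half-disc of radius $4\rho$, and $0<\operatorname{Im}\varphi<\pi n$. The gradient estimate for bounded harmonic functions gives
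$$|\varphi'(z)|\le Cn/\operatorname{Im}z\qquad(|z|\le2\rho,\ \operatorname{Im}z>0).$$
Integrate along the segment from $iy$ to $z$, let $\eta\to0$, and use the symmetry under conjugation. For nonreal $|z|\le2\rho$ this gives
$$|\Psi(t,z)|\le|\Psi(t,iy)|\exp\Big(C_\rho n\Big(1+\log^+\frac1{|\operatorname{Im}z|}\Big)\Big).$$
The logarithm on the right is locally integrable. The sub-mean inequality for $\log|\Psi(t,\cdot)|$ on unit discs completes the proof. ∎

Fix $m\ne0$ and an integer $R\ge2$, and put $\rho=3|m|R$. Constants $C'$ below may depend on $m$ and $R$. By Cauchy's inequality at $z=1$ and Proposition 4.2,
$$S_r:=\max_{|t|,|z|\le\rho}|\Psi(t,z)|\ge|e_k(i\tau)|\ge e^{br^d},$$
where the maximum is over complex $t$ and $z$. Let it be attained at $(t_*,z_*)$.

By (2.4), on $|t|\le\rho$ the function $\Psi(\cdot,z_*)$ is within $1$ of a polynomial $P$ of degree at most $N\le Cr^{d-1}$. Bernstein's growth inequality for polynomials gives
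$$\max_{|t|\le\rho}|P(t)|\le(C')^N\max_{1\le y\le2}|P(my)| .$$
Since $S_r\ge e^{br^d}$, the additive errors are negligible. So, for large $r$, some $y_r\in[1,2]$ satisfies
$$|\Psi(my_r,z_*)|\ge e^{-C'r^{d-1}}S_r.$$

Now put
$$\psi_r(z)=F(i\tau,mz,z)=\Psi(-imz,z),\qquad u_r=r^{1-d}\log\big(|\psi_r|/S_r\big).$$
The function $u_r$ is subharmonic and nonpositive on $|z|\le3R$. Since $\psi_r(iy_r)=\Psi(my_r,iy_r)$, Lemma 6.1 gives $u_r(iy_r)\ge-C'$. The sub-mean inequality on the disc of radius $R+2$ about $iy_r$ then gives
$$\int_{|z|<R}|u_r|\le C'.$$

Sum over all sufficiently large $r$ that are powers of $2$:
$$u=\sum_r r^{-1/2}u_r .$$
This is a decreasing limit of subharmonic functions, and it is integrable on $|z|<R$. Hence it is subharmonic, and
$$\mathcal E_{m,R}=\{z\in(-R,R):u(z)=-\infty\}$$
has logarithmic capacity zero.

Let $z\in(-R,R)\setminus\mathcal E_{m,R}$. Then $u_r(z)\ge r^{1/2}u(z)$. So, for all large dyadic $r$,
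$$\log|F(i\tau,mz,z)|\ge br^d-|u(z)|\,r^{d-1/2}\ge br^d/2 .$$

We apply Lemma 3.1 to $f=F(\cdot,mz,z)$. For large $r$, (2.4) gives its first hypothesis, with $C_0$ depending only on $V$. On the real segments, (2.5) gives $\|mzK(x,z)\|\le\frac12$ and shows that
$$\operatorname{tr}\operatorname{Log}\big(I+mzK(x,z)\big)=O(r^{d-2}).$$
So the second hypothesis holds as well.

By Lemma 3.1 and (R), $n_m(4Dr;zV)\ge\delta r^d$ for all large dyadic $r$, with $\delta$ depending only on $V$. Since $n_m$ is nondecreasing, the theorem follows with
$$c=\delta(8D)^{-d},\qquad \mathcal E=\bigcup_{m,R}\mathcal E_{m,R}.\qquad∎$$

## 7. Proof of Theorem C

Fix $m\ne0$. Constants in this section may depend on $m$. Put
$$f(\lambda)=F(\lambda,m)\,e^{-m\operatorname{tr}K_0(\lambda)},\qquad \operatorname{tr}K_0(\lambda)=-i\beta(\lambda)\,|\mathbb S|\int V .$$
Increase $r_0$ so that $\|mK(x)\|\le\frac12$ for real $|x|\ge r_0$, and so that $f$ has no zeros on the arc $|\lambda|=r_0$. Let $\Omega=\{\operatorname{Im}\lambda\ge0,\ |\lambda|\ge r_0\}$, and set
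$$q=\max(0,d-3),\qquad M(R)=\max_{H(r_0,R)}\log^+|f|.$$
By (2.4), $M(R)\le CR^d$.

**Step 1: the quadratic term on the contour.** On the real part of $\partial\Omega$ we have $f=e^{\ell}$, where
$$\ell(x)=\sum_j\big[\operatorname{Log}(1+m\mu_j)-m\mu_j\big]+m\operatorname{tr}(K-K_0).$$
By Lemma 2.2,
$$|\ell(x)|\le C|x|^{d-3}. \tag{7.1}$$
Since $\operatorname{tr}K_0(x)$ is purely imaginary, (2.7) gives
$$\operatorname{Re}\ell(x)=\tfrac12\sum_j\log\big(1+m(m-\epsilon)|\mu_j|^2\big)\ge0 .$$
On the half-line where $\epsilon=-\operatorname{sgn}m$, this is at least $c|x|^{d-3}$. As $d-2$ is even,
$$\operatorname{Re}\int_{s<|x|<t}\frac{\ell(x)}{x^{d-2}}\,dx\ge c\log\frac ts\qquad(r_0\le s<t). \tag{7.2}$$

**Step 2: an interior estimate.** Let $R$ be large, and let $Z=Z(R)$ be one plus the number of zeros of $f$ in $H(r_0,2R)$. By (R), $Z\le1+n_m(2R)$. Factor $f=\mathcal Be^g$ there, as in (3.2).

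The zeros of $f$ stay a fixed distance from the inner arc. So each factor of $\mathcal B$ has a continuous logarithm on $\partial\Omega$, bounded independently of the factor. By (7.1), we can choose $g$ with
$$|g(\lambda)|\le C(|\lambda|^q+Z)\qquad(\lambda\in\partial\Omega,\ |\lambda|\le2R). \tag{7.3}$$

Put $U=R^q+Z$. For a suitable $C$, the function $(\operatorname{Re}g-CU)_+$ vanishes on this part of $\partial\Omega$. Extended by zero, it is subharmonic in $|\lambda|<2R$. By (3.3),
$$\operatorname{Re}g\le A:=C_1\big(M(2R)+U\big)\quad\text{on } H(r_0,R),$$
for any sufficiently large constant $C_1\ge e$. Let $h=g/(2A-g)$.

Put $\chi(\lambda)=(\lambda+iZ^{1/q})^q$ if $q\ge1$, and $\chi=Z$ if $q=0$. Then $|\chi|$ is comparable to $|\lambda|^q+Z$ on $\Omega$. By (3.4) and (7.3), the function $Ah/\chi$ is bounded by $C$ on $\partial\Omega\cap H(r_0,R)$, and by $CA/U$ on $|\lambda|=R$. So (3.1) gives
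$$A|h(\lambda)|\le C_2(|\lambda|^q+Z)\,(A/U)^{2|\lambda|/R}\qquad\text{on } H(r_0,R), \tag{7.4}$$
with $C_2$ independent of $C_1$.

Fix $C_1\ge2e^2C_2$, and define
$$R_*=\frac R{\log(A/U)} .$$
Since $e\le A/U\le CR^d$, we have $cR/\log R\le R_*\le R$. For $|\lambda|\le R_*$, (7.4) gives $|h|\le\frac12$. Hence, by (3.4),
$$|g(\lambda)|\le C(|\lambda|^q+Z)\qquad\text{on } H(r_0,R_*). \tag{7.5}$$

**Step 3: $Z\ge cR_*^p$ for all large $R$.**

*The case $d\ge4$.* Here $p=q=d-3$. Put $s=r_0Z^{1/q}$. If $s\ge R_*$, there is nothing to prove. Otherwise, integrate $g(\lambda)\lambda^{-q-1}$ around $\partial H(s,R_*)$.

By (7.5), the two arcs contribute $O(1)$. On the real segments $\operatorname{Re}g=\operatorname{Re}\ell$, so by (7.2) their contribution has real part at least $c\log(R_*/s)$. The total is zero by Cauchy's theorem. Hence $R_*\le Cs$, as claimed.

*The case $d=2$.* Here $q=0$, and (7.5) gives $M(R_*)\le CZ$. It is enough to show that $M(t)\ge ct$ for large $t$.

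By (7.1), $f-1=\ell+O(x^{-2})$ on the real axis, and $\Phi(\lambda)=\lambda(f(\lambda)-1)$ is bounded on $\partial\Omega$ by some $M_0\ge1$. If $\Phi$ were bounded on $\Omega$, Cauchy's theorem would give
$$\int_{r_0<|x|<t}(f-1)\,dx=O(1),$$
contradicting (7.2). So there is $\lambda_0\in\Omega$ with $|\Phi(\lambda_0)|\ge eM_0$. By (3.1),
$$1\le\frac{2|\lambda_0|}t\big(M(t)+\log 2t\big)\qquad(t>|\lambda_0|).$$
Thus $M(t)\ge ct$ for large $t$.

**Step 4: conclusion.** Step 3 gives $n_m(2R)\ge c(R/\log R)^p$ for all large $R$. This is the second assertion.

For the first, let $T(R)=M(R)+R^q$. Since $1\le T(R)\le CR^d$, there are arbitrarily large $R$ with
$$T(2R)\le8^{d+1}T(R/4).$$
On $H(r_0,R/4)$, (3.4) and (7.4) give $\log|f|\le4A|h|\le C(AU)^{1/2}$. Therefore $T(R/4)\le C(AU)^{1/2}$. For the radii just chosen,
$$A\le C_1\big(T(2R)+U\big)\le C(AU)^{1/2}.$$
Thus $A\le CU$, and so $R_*\ge cR$. By Step 3, $n_m(2R)\ge cR^p$ along this sequence. ∎
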